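\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newenvironment{pf}{\paragraph{{\sc Proof}}}{\qed\par\medskip}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\hreg}{\h^{\mathrm{reg}}}
\newcommand{\wth}{\widetilde{\h}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\IP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bS}{\mathbf S}
\newcommand{\sfb}{\mathsf b}
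\newcommand{\sfy}{\mathsf y}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfG}{\mathsf G}
\newcommand{\sfH}{\mathsf H}
\newcommand{\RH}{\operatorname{RH}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\half}{\tfrac12}
\newcommand{\aand}{\qquad\text{and}\qquad}

\begin{document}

\title[S--duality for ADE quivers]
{S--duality for ADE quivers and the classical trigonometric Casimir connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the self--dual Nekrasov partition function of any conformal
quiver gauge theory of finite ADE type continues holomorphically to the
universal cover of the complement of the root subtori, and that its Fourier
transform is covariant under the affine braid group. This establishes, for
these functions, the S--duality predicted by Katz, Mayr and Vafa. The proof
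identifies the Fourier transform with a $\tau$--function of the classical limit
of the trigonometric Casimir connection, and computes its monodromy. The latter
is a loop version of the De Concini--Kac--Procesi classical limit of the
quantum Weyl group action.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $\g$ be a complex simple Lie algebra with Cartan subalgebra $\h$, and let
$\hreg$ be the set of $x\in\h$ such that $e^{\alpha(x)}\neq1$ for every root
$\alpha$. Toledano Laredo's trigonometric Casimir connection \cite{TL} is a flat
connection on $\hreg$ with coefficients in the Yangian of $\g$. It is
equivariant under the affine Weyl group, so its monodromy is an action of the
affine braid group $B=\pi_1(\hreg/\Waff)$. He conjectured that this action comes
from the quantum Weyl group of the quantum loop algebra, and proved this with
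Gautam for $\g=\mathfrak{sl}_2$ and tensor products of evaluation modules
\cite{GTL}.

The connection also has a classical limit, which is a nonlinear Hamiltonian
system with times $x\in\hreg$. We compute the monodromy of a family of solutions
of this system, and use it to answer a question in four--dimensional gauge
theory, where the same space and the same group have long been expected to
appear.

\subsection{}

Assume that $\g$ is simply laced, and regard its Dynkin diagram as a quiver.
Positive integers $n_i$ such that $\sum n_i\alpha_i$ is dominant determine a
conformal $\cN=2$ gauge theory with gauge group $\prod U(n_i)$. Its instanton
partition function $Z(q;a,m)$ \cite{Ne} is a power series in couplings $q_i$.
The coefficients are sums over tuples of partitions, and are rational in the
Coulomb parameters $a$ and the masses $m$. We work throughout in the self--dual
background $\epsilon_1+\epsilon_2=0$, and write $q_i=\pm e^{\alpha_i(x)}$, with
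the signs given in \ref{ss:Z}.

Katz, Mayr and Vafa argued from string theory that the couplings of this theory
are moduli of flat bundles of type $\g$ on a degenerate elliptic curve, and that
the fundamental group of this moduli space acts by dualities \cite{KMV}.
Nekrasov and Pestun derived the corresponding Seiberg--Witten geometry from the
limit $\epsilon_1,\epsilon_2\to0$ of $Z$ \cite{NP}. For $Z$ itself, this picture
predicts two properties which are not visible on the series. Its singularities
should lie on the root subtori $e^\alpha=1$, and its continuation along any
element of $B$ should again be expressible by the instanton series of the same
theory.

\subsection{}\label{ss:thm1}

Let $\wth$ be the universal cover of $\hreg$. We regard the weak coupling region
\[\cC=\{x\in\h\,|\,\Re\alpha_i(x)<0\text{ for all }i\}\]
as a subset of $\wth$. Our first result is the following.

\begin{thm}
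Assume that no two Coulomb parameters at the same node differ by an integer.
Then $Z(q;a,m)$ converges for $|q_i|<1$, and extends from $\cC$ to a holomorphic
function on $\wth$. The extension is jointly holomorphic in $(x,a,m)$.
\end{thm}

For example, the highest root of $\mathsf E_8$ defines a theory with ranks
$2,3,4,5,6,4,2,3$ and one flavour. Its partition function is a sum over
$29$--tuples of partitions, and continues along any path in $(\C^\times)^8$
which avoids $120$ explicit hypersurfaces.

\subsection{}\label{ss:thm2}

Let $\cZ(x;a)$ be the product of $Z$ with its classical and one--loop factors.
The dual partition function of Nekrasov and Okounkov \cite{NO} is the Fourier
series
\[\tau(x;a,\eta)=\sum_p\eta^p\,\cZ(x;a+p)\]
over the integer vectors $p$ whose entries add up to zero at each node. Call
$(a,m)$ \emph{generic} if its entries are pairwise distinct modulo $\Z$.

In Section \ref{se:braid}, we define an explicit action of $B$ on a set $\cM$ of
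rational matrix functions. In \ref{ss:S}, we attach a point $\bS(a,\eta)\in\cM$
to any generic parameters. The main result of this paper is the following.

\begin{thm}
Fix masses $m$ which are distinct modulo $\Z$, and let $\sfb\in B$.
\begin{enumerate}
\item For generic $(a,m)$, the series $\tau(x;a,\eta)$ converges on $\cC$, and
extends to a nonzero holomorphic function on $\wth$.
\item For $(a,\eta)$ outside a proper analytic subset, there are generic
$(a',\eta')$ such that $\sfb\cdot\bS(a,\eta)=\bS(a',\eta')$.
\item Whenever this relation holds, there is a constant $\mathsf C\neq0$ such that
\[\tau(\sfb x;a',\eta')=\mathsf C\,\tau(x;a,\eta)\qquad\text{for all }x\in\wth\]
\end{enumerate}
\end{thm}

Thus, in each of the regions $\sfb^{-1}\cC$, the continuation of $\tau$ is given
by a convergent instanton expansion in the dual couplings. Formulae for the dual
Coulomb parameters are given in \ref{ss:explicit}.

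\subsection{}

The convergence of Nekrasov's series is studied in \cite{FM,ABT,LF}. For linear
quivers with equal ranks, $\tau$ is known to be the isomonodromic
$\tau$--function of a Fuchsian differential system. This was discovered by
Gamayun, Iorgov and Lisovyy for Painlev\'e VI \cite{GIL}, and proved and extended
in \cite{ILT,GL,GaIL}. In that case, analytic continuation and duality follow
from the theorems of Miwa and Malgrange \cite{Mi,Ma}.

That approach regards the couplings as positions of points on a line. It is
therefore tied to type $\mathsf A$, as is the $(\mathfrak{gl}_k,\mathfrak{gl}_n)$
duality between the Casimir and KZ connections on which \cite{GTL} rests. As far
as we know, Theorems \ref{ss:thm1} and \ref{ss:thm2} are the first results on the
continuation of $Z$ beyond weak coupling in types $\mathsf D$ and $\mathsf E$.

\subsection{}

We replace the differential system by a difference equation
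\[Y(u+\half)=\sfA(u)\,Y(u-\half)\]
where $\sfA$ is a rational function with values in the adjoint group of $\g$, and
$\sfA(\infty)=e^x$. Its monodromy is Birkhoff's connection matrix \cite{Bi,Bor2},
and $\cM$ is a set of such matrices. The proof has three steps.
\begin{enumerate}
\item Varying $x$ while fixing the connection matrix is the classical limit of
the trigonometric Casimir connection (Proposition \ref{ss:casimir}).
\item Birkhoff's Riemann--Hilbert problem is well posed over a domain attached to
an alcove. Passing to a neighbouring alcove changes the connection matrix by an
explicit operator $T_j$, and these operators give the monodromy (Theorem
\ref{ss:global}).
\item The series $\tau$ is a sum of correlation functions in the basic
representation of the affine Lie algebra of $\g$. The expectation value of the
current then solves the Riemann--Hilbert problem (Theorem \ref{ss:kyiv}).
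\end{enumerate}

Steps (1) and (2) are an affine version of Boalch's theorem \cite{Bo}, which
identifies the monodromy of the classical rational Casimir connection with the De
Concini--Kac--Procesi limit of the quantum Weyl group action \cite{DKP}. The
operators $T_j$ are given by the formula of that action, applied to the loop
group. Our treatment of the zeros of $\tau$ follows Malgrange \cite{Ma}. Step (3)
draws on the vertex operator description of ADE matrix models \cite{Ko}, and on
Borodin's method of obtaining difference equations from discrete Riemann--Hilbert
problems \cite{Bor1}. Nekrasov functions were used to solve a $q$--difference
Riemann problem of rank two in \cite{JNS}.

\subsection{}

We do not compute the constant $\mathsf C$ in general. Nor do we treat affine
quivers, or backgrounds with $\epsilon_1+\epsilon_2\neq0$.

\subsection{Outline of the paper}

Section \ref{se:Z} defines the partition functions. Section \ref{se:braid}
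describes the actions of $B$ on $\wth$ and $\cM$. In Section \ref{se:RH}, we study
the Riemann--Hilbert problem and its $\tau$--functions, and relate them to the
Casimir connection. Their monodromy is computed in Section \ref{se:monodromy}.
Section \ref{se:gas} rewrites the dual partition function as a Coulomb gas, and
Section \ref{se:solution} uses this to solve the Riemann--Hilbert problem. The two
theorems above are deduced in Section \ref{se:main}.

\section{Partition functions}\label{se:Z}

\subsection{Notation}

We write $\iota=\sqrt{-1}$ and $\N=\{0,1,\ldots\}$. Let $\Delta$ be the root
system of the simply laced Lie algebra $\g$, with simple roots
$\{\alpha_i\}_{i\in I}$, highest root $\vartheta$, fundamental weights $\varpi_i$
and $\rho=\sum\varpi_i$. Let $Q\subset P$ be the root and weight lattices. We
identify $\h$ with $\h^*$ by the invariant form such that $(\alpha,\alpha)=2$ for
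$\alpha\in\Delta$. Choose root vectors with $(e_\alpha,e_{-\alpha})=1$, and set
$e_i=e_{\alpha_i}$, $f_i=e_{-\alpha_i}$.

Let $G\subset GL(\g)$ be the adjoint group, $H$ its maximal torus and $N_\pm$ its
opposite unipotent subgroups. For $\mu\in\h$, set $t^\mu=\exp(\mu\log t)\in H$.
This is a loop in $G$ if $\mu\in P$, and that loop is contractible if and only if
$\mu\in Q$. For $h\in H$, we denote by $h^\alpha\in\C^\times$ the value of the
root $\alpha$ on $h$. Finally, $\cO$ stands for the ring of holomorphic germs at
the point under discussion.

\subsection{Quiver data}

Let $K=\bigsqcup_iK_i$ and $F=\bigsqcup_iF_i$ be finite sets, with
$|K_i|=n_i>0$. Write $\alpha_k=\alpha_i$ for $k\in K_i$ and $\varpi_f=\varpi_i$
for $f\in F_i$. The theory is conformal if
\begin{equation}\label{eq:conformal}
\sum_{f\in F}\varpi_f=\sum_{k\in K}\alpha_k
\end{equation}
which we assume. Its parameters are $a\in\C^K$ and $m\in\C^F$.

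Orient the Dynkin diagram. For $k\in K_i$ and $l\in K_j$, set $d_{kl}=1$ if there
is an arrow $i\to j$, $d_{kl}=-1$ if $i=j$, and $d_{kl}=0$ otherwise. Thus
$d_{kl}+d_{lk}=-(\alpha_k,\alpha_l)$. The integer $\nu_k=\sum_ld_{lk}$ only
depends on the node of $k$.

\subsection{The instanton partition function \cite{Ne,NP}}\label{ss:Z}

For partitions $\lambda,\mu$ with transposes $\lambda^t,\mu^t$, set
\[N_{\lambda\mu}(u)=\prod_{(r,s)\in\lambda}(u+\lambda_r+\mu^t_s-r-s+1)
\prod_{(r,s)\in\mu}(u-\mu_r-\lambda^t_s+r+s-1)\]
Let $c(\square)=s-r$ be the content of the box $\square=(r,s)$, and put
$q_k=(-1)^{\nu_k}e^{\alpha_k(x)}$. Then
\[Z=\sum_{(\lambda_k)_{k\in K}}\ \prod_kq_k^{|\lambda_k|}
\prod_{i}\prod_{\substack{k\in K_i\\f\in F_i}}\prod_{\square\in\lambda_k}
(a_k-m_f+c(\square))\prod_{k,l\in K}N_{\lambda_k\lambda_l}(a_k-a_l)^{d_{kl}}\]
Here we used homogeneity to set $\epsilon_1=-\epsilon_2=1$. Since the quiver is a
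tree, the bifundamental masses have been absorbed into $a$ and $m$.

We shall use the standard identity (see \cite[Thm. 2.11]{NY} and its proof)
\begin{equation}\label{eq:Ny}
N_{\lambda\mu}(u)=\prod_{\square\in\lambda}\sfy_\mu(u+c(\square))
\prod_{\square\in\mu}(u-c(\square))
\end{equation}
where
\[\sfy_\mu(u)=u\prod_{\square\in\mu}\frac{(u-c(\square))^2-1}{(u-c(\square))^2}\]
The zeros of $\sfy_\mu$ are simple, and are the contents of the boxes which can
be added to $\mu$.

\subsection{The dual partition function \cite{NO}}

Let $\sfG$ be the Barnes function, so that $\sfG(u+1)=\Gamma(u)\sfG(u)$. For
generic $(a,m)$, set $\cZ=\cZ_0\,Z$, where
\begin{multline*}
\cZ_0(x;a)=\exp\Big(\half\sum_ka_k^2\,(\alpha_k(x)+\pi\iota\nu_k)
-\half\sum_fm_f^2\,\varpi_f(x)\Big)\\
\times\prod_i\prod_{k\in K_i,\,f\in F_i}\sfG(1+a_k-m_f)
\prod_{k,l\in K}\sfG(1+a_k-a_l)^{d_{kl}}
\end{multline*}
This factor is finite and nonzero. For $\eta\in(\C^\times)^K$, define
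\begin{equation}\label{eq:tau}
\tau(x;a,\eta)=\sum_{p\in\Z^K:\ \sum p_k\alpha_k=0}\eta^p\,\cZ(x;a+p)
\end{equation}

\section{The affine braid group and connection matrices}\label{se:braid}

\subsection{Affine roots}\label{ss:alcove}

An affine root is a nonzero function $\gamma=\alpha+2\pi\iota n$ on $\h$, where
$\alpha\in\Delta\cup\{0\}$ and $n\in\Z$. Its root space is
$\g_\alpha z^n\subset\g[z,z^{-1}]$. The simple affine roots are the $\alpha_i$ and
$\alpha_0=2\pi\iota-\vartheta$, with $e_0=ze_{-\vartheta}$ and
$f_0=z^{-1}e_\vartheta$. The corresponding reflections $s_j$, $j\in I\sqcup\{0\}$,
generate $\Waff=W\ltimes2\pi\iota Q$. We denote the linear part of $s_j$ by
$\bar s_j$.

For $|\varphi|<\pi/2$, consider the convex open set
\[U_\varphi=\{x\in\h\,|\,\Im(e^{\iota\varphi}\alpha_j(x))>0
\text{ for all }j\in I\sqcup\{0\}\}\subset\hreg\]
A point $x$ lies in $U_\varphi$ if and only if
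\begin{equation}\label{eq:line}
\frac1{2\pi}\left(\Im x+\tan\varphi\,\Re x\right)
\end{equation}
lies in the fundamental alcove. As $\varphi$ varies, \eqref{eq:line} describes a
line or a point. This is contained in no wall precisely when $x\in\hreg$.

\subsection{The group $B$}\label{ss:B}

The group $B$ consists of the lifts to $\wth$ of the elements of $\Waff$. By
\eqref{eq:line}, the set $\{(x,\varphi)\,|\,x\in U_\varphi\}$ is contractible. We
fix a lift of it, and thereby regard each $U_\varphi$ as a subset of $\wth$. We
lift $\cC$ so that it contains $\cC\cap U_0$. By \ref{ss:alcove}, the sets
$\sfb^{-1}U_\varphi$ cover $\wth$. For fixed $\varphi$, they are pairwise disjoint.

The set of triples $(x,\varphi,\varphi')$ with $\varphi<\varphi'$,
$x\in U_\varphi$ and $s_jx\in U_{\varphi'}$ is open, with nonempty convex fibres
over $(\varphi,\varphi')$, and is therefore connected. Hence there is a unique
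lift $\sfb_j$ of $s_j$ such that $\sfb_jx\in U_{\varphi'}\subset\wth$ for all
these triples. It corresponds to a half--turn around $\alpha_j=0$, with the same
orientation for each $j$. By \cite{vdL}, $B$ is generated by the $\sfb_j$, subject
to the braid relations of the affine Dynkin diagram.

\subsection{Connection matrices}

Let $\cN_+$ be the group of holomorphic germs $g$ at $z=0$, with values in $G$,
such that $g(0)\in N_+$. Define $\cN_-$ similarly, using $z=\infty$ and $N_-$. The
logarithm of $g\in\cN_+$ (resp. $\cN_-$) is a sum of root vectors for positive
(resp. negative) affine roots. The coefficient of $e_j$ (resp. $f_j$) in it is an
additive character of $\cN_\pm$. Its kernel $\cN_\pm^j$ is normalised by $H$,
$\exp(\C e_j)$ and $\exp(\C f_j)$.

Let the masses be distinct modulo $\Z$, and set $\zeta_f=-e^{2\pi\iota m_f}$.
Define $\cM$ to be the set of pairs $\bS=(\theta,S)$, where $\theta\in\h$ and
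$S(z)$ is a rational map from $\IP^1$ to $G$ such that
\begin{itemize}
\item[(M1)] $S$ is regular away from the points $\zeta_f$, and lies in
$G(\cO)(z-\zeta_f)^{-\varpi_f}G(\cO)$ near $\zeta_f$.
\item[(M2)] $S(0)\in e^{\pi\iota\theta}N_+$ and
$S(\infty)\in N_-e^{-\pi\iota\theta}$.
\end{itemize}

\subsection{The operators $T_j$}\label{ss:T}

By (M2), there are unique $\xi_\pm\in\C$ and $k_\pm\in\cN_\pm^j$ such that
\begin{equation}\label{eq:k}
S=e^{\pi\iota\theta}\,k_+\exp(\xi_+e_j)\aand
S=\exp(\xi_-f_j)\,k_-\,e^{-\pi\iota\theta}
\end{equation}
near $0$ and $\infty$ respectively. Let $n_j=\exp(e_j)\exp(-f_j)\exp(e_j)$, and set
\begin{equation}\label{eq:T}
T_j(\theta,S)=\left(\bar s_j\theta,\
n_j\exp(-\xi_-f_j)\,S\,\exp(-\xi_+e_j)\,n_j^{-1}\right)
\end{equation}

\begin{prop}
The assignment $\sfb_j\mapsto T_j$ defines an action of $B$ on $\cM$, which
preserves holomorphic families.
\end{prop}
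\begin{pf}
The new matrix satisfies (M1). By \eqref{eq:k}, it lies in
$\exp(\xi_-e_j)e^{\pi\iota\bar s_j\theta}\cN_+^j$ near $0$, and in
$\cN_-^je^{-\pi\iota\bar s_j\theta}\exp(\xi_+f_j)$ near $\infty$. It therefore
satisfies (M2). Moreover, $\xi_\pm$ can be read off from it, so solving
\eqref{eq:T} for $S$ gives an inverse of $T_j$. Both maps clearly preserve
holomorphic families.

Let $w=s_{j_r}\cdots s_{j_1}$ be a reduced expression. The product
$n_w=n_{j_r}\cdots n_{j_1}$ only depends on $w$. Let $N_w^\pm$ be the group
generated by the root subgroups of $\pm\gamma$, where $\gamma$ ranges over the
positive affine roots made negative by $w$. By induction on $r$, the operator
$T_{j_r}\cdots T_{j_1}$ maps $S$ to $n_wv_-Sv_+n_w^{-1}$ for some
$v_\pm\in N_w^\pm$. Since $v_-\in n_w^{-1}\cN_+n_w$, condition (M2) for this matrix
gives
\[e^{-\pi\iota\theta}Sv_+\in n_w^{-1}\cN_+n_w\]
This determines $v_+$, because $N_w^+\cap n_w^{-1}\cN_+n_w=\{1\}$. The condition at
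$\infty$ determines $v_-$ in the same way. The operator is therefore independent
of the reduced expression, which gives the braid relations.
\end{pf}

\section{The Riemann--Hilbert problem}\label{se:RH}

\subsection{}\label{ss:RH}

From now on, $z=e^{2\pi\iota u}$. The singularities of $S$ in the $u$--plane lie in
the union of the two disjoint sets
\[\Sigma_\pm=\bigcup_f\left(m_f\mp(\half+\N)\right)\]
Let $\Pi_\pm$ be the half--planes $\pm\Re(e^{-\iota\varphi}u)\geq0$. For
$x\in U_\varphi$ and $\bS\in\cM$, the problem $\RH(x,\varphi;\bS)$ asks for
holomorphic maps $Y_\pm:\C\setminus\Sigma_\pm\to G$ such that
\begin{itemize}
\item[(R1)] $Y_+=Y_-\,S$.
\item[(R2)] $\Phi_\pm=Y_\pm\cdot(\pm u)^{-\theta}e^{-ux}$ tends to $1$ as
$u\to\infty$ in $\Pi_\pm$.
\end{itemize}
Powers are defined by the principal logarithm. By Liouville's theorem, there is at
most one solution.

Conjugation by $e^{ux}$ turns a root vector of the affine root $\gamma$ into a
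constant multiple of $e^{u\gamma(x)}$. This gives the following estimate.
\begin{itemize}
\item[(E)] Let $g\in\cN_+$ (resp. $\cN_-$), and consider a closed sector in the
open upper (resp. lower) half--plane. If $\Re(u\gamma(x))<0$ on this sector for
each $\gamma$ which occurs in $\log g$, then the conjugate of $g$ by
$e^{ux}(\pm u)^\theta$ tends to $1$ exponentially there.
\end{itemize}
For $\pm\Im u>0$, the jump $J=\Phi_-^{-1}\Phi_+$ prescribed by (R1) is the conjugate
of $e^{\mp\pi\iota\theta}S\in\cN_\pm$ by $e^{ux}u^\theta$. Since $x\in U_\varphi$, it
tends to $1$ exponentially in small sectors around both ends of the line
$\ell=\Pi_+\cap\Pi_-$.

\subsection{Loop groups \cite[Ch. 4, 8, 11]{PS}}

Let $LG$ be the group of smooth loops on a circle $|u|=R$. Let $L^+$ consist of
those which extend holomorphically inside it, and $L_1^-$ of those which extend
outside it with value $1$ at $\infty$. We need two facts.
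\begin{itemize}
\item[(L1)] The map $(g_-,g_+)\mapsto g_-^{-1}g_+$ is a biholomorphism from
$L_1^-\times L^+$ onto an open subset of $LG$, the big cell.
\item[(L2)] The loop group of the simply connected cover of $G$ has a holomorphic
central extension by $\C^\times$, split over $L^+$ and $L_1^-$, with Lie algebra
$L\g\oplus\C\mathsf K$ and adjoint action
\[\Ad(g)y=gyg^{-1}+\frac1{2\pi\iota}\oint(g^{-1}\partial_ug,y)\,du\cdot\mathsf K\]
This extension carries a holomorphic function $\sigma$ which vanishes off the big
cell, and satisfies $\sigma(g_-^{-1}c\,g_+)=c$ for $c\in\C^\times$. It is the vacuum
matrix coefficient of the basic representation.
\end{itemize}

\subsection{}\label{ss:local}

Let $\bS$, together with the masses, depend holomorphically on a point $t$ of a
complex manifold $\cP$.

\begin{lem}
Each point of $U_\varphi\times\cP$ has a neighbourhood which carries a holomorphic
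function $\sigma$, and a holomorphic $1$--form $\omega$ in the $x$--directions, with
the following properties.
\begin{enumerate}
\item $\RH(x,\varphi;\bS(t))$ is solvable if and only if $\sigma(x,t)\neq0$.
\item Where $\sigma\neq0$, the solution is holomorphic in $(x,t)$. The functions
$\Phi_\pm$ have a common asymptotic expansion
$\exp(\Phi_1u^{-1}+\Phi_2u^{-2}+\cdots)$, locally uniformly in $(x,t)$, in sectors
slightly larger than $\Pi_\pm$.
\item $-(\Phi_1,dx)=d_x\log\sigma+\omega$.
\end{enumerate}
\end{lem}
\begin{pf}
We first solve the problem near $\infty$. Let $\varrho_R$ be a standard cutoff
function on $\ell$, equal to $0$ for $|u|\leq R$ and to $1$ for $|u|\geq R+1$. Then
$J_R=\exp(\varrho_R\log J)$ is a smooth loop on the circle $\ell\cup\infty$, which
agrees with $1$ to infinite order at $\infty$. It is holomorphic in $(x,t)$, and
tends to $1$ in the $C^\infty$ topology as $R\to\infty$. Apply (L1) to this circle.
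For large $R$, and $(x,t)$ near the given point, we get
\[J_R=(\Phi_-^\infty)^{-1}\Phi_+^\infty\]
where $\Phi_\pm^\infty$ are smooth on $\Pi_\pm\cup\infty$, holomorphic in the
interior and in $(x,t)$, and may be normalised to be $1$ at $\infty$. They have the
same Taylor series there. For $|u|>R+1$, the relation $\Phi_+^\infty=\Phi_-^\infty J$
extends each of them across $\ell$, with the same expansion in a slightly larger
sector. Set $Y_\pm^\infty=\Phi_\pm^\infty e^{ux}(\pm u)^\theta$.

Next, choose $R'>R+1$ such that $|u|<R'$ on $\Pi_\pm\cap\Sigma_\pm$. Let $D$ be the
disc $|u|<R'+2$, and $\cP_1\subset\cP$ a small ball. The complements of $\Sigma_+$
and $\Sigma_-$ cover $D\times\cP_1$, and $S$ is the transition function of a
holomorphic $G$--bundle for this covering. By Grauert's theorem, such a bundle on a
contractible Stein manifold is trivial. This gives holomorphic maps $Y_\pm^0$ from
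$D\setminus\Sigma_\pm$ to $G$, independent of $x$, with $Y_+^0=Y_-^0S$.

The functions $Y_\pm^\infty(Y_\pm^0)^{-1}$ glue to a holomorphic map $g$ from the
annulus $R'<|u|<R'+2$ to $G$. Solutions of the problem correspond to factorisations
$g=g_-^{-1}g_+$, by
\[Y_\pm=g_-Y_\pm^\infty=g_+Y_\pm^0\]
If $g$ is not contractible, there are none, and we take $\sigma=0$. Otherwise, lift
$g$ holomorphically to an element $\hat g$ of the central extension, and put
$\sigma=\sigma(\hat g)$. Then (1) and (2) follow from (L1) and (L2).

Write $d_x\hat g\,\hat g^{-1}=\Theta+\omega_0\mathsf K$, where $\omega_0$ is
holomorphic. The form $\Theta=d_xY_\pm^\infty(Y_\pm^\infty)^{-1}$ is holomorphic for
$|u|>R'$, and equals $u\,dx+O(1)$. On the big cell, $\hat g=g_-^{-1}\sigma g_+$.
Comparing the central components of $\Ad(g_-)(d_x\hat g\,\hat g^{-1})$ gives
\[d_x\log\sigma=\omega_0+\frac1{2\pi\iota}\oint(g_-^{-1}\partial_ug_-,\Theta)\,du
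=\omega_0-(g_1,dx)\]
where $g_-=1+g_1u^{-1}+\cdots$. Since $\Phi_1=g_1+\Phi_1^\infty$, and
$\Phi_1^\infty$ is holomorphic in $(x,t)$, this proves (3).
\end{pf}

\subsection{$\tau$--functions}\label{ss:tau}

Let $V\subset U_\varphi$ be convex and open. We call a holomorphic function $\tau$ on
$V\times\cP$ a \emph{$\tau$--function for $(\varphi,\bS)$} if no $\tau(\cdot,t)$
vanishes identically and if, wherever $\tau\neq0$, the problem
$\RH(x,\varphi;\bS(t))$ is solvable and
\begin{equation}\label{eq:dlog}
d_x\log\tau=-(\Phi_1,dx)
\end{equation}

\begin{prop}
A $\tau$--function on $V\times\cP$ extends to one on $U_\varphi\times\cP$.
\end{prop}
\begin{pf}
Let $V_1\times\cP_1$ be a product of balls on which Lemma \ref{ss:local} applies,
with $V_1\cap V\neq\emptyset$. No $\sigma(\cdot,t)$ vanishes identically. By
\eqref{eq:dlog}, $\omega$ is closed in $x$ on an open set, and therefore everywhere.
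Write $\omega=d_xh$ with $h$ holomorphic. On $(V\cap V_1)\times\cP_1$, the ratio
$\tau/(\sigma e^h)$ is a function $c(t)$. It is holomorphic and nowhere zero since,
for each $t$, there is an $x$ at which both $\tau$ and $\sigma$ are nonzero. Thus
$c\,\sigma e^h$ extends $\tau$ to a $\tau$--function on $V_1\times\cP_1$.

It follows that $\tau$ continues along any segment of $U_\varphi$, locally in $t$.
These continuations glue because $U_\varphi$ is convex.
\end{pf}

\subsection{The classical trigonometric Casimir connection}\label{ss:casimir}

In terms of Drinfeld's generators $y,J(y)$ of the Yangian, the connection of
\cite{TL} is
\[d-\frac{\hbar}2\sum_{\alpha>0}\frac{e^\alpha+1}{e^\alpha-1}\,
(e_\alpha e_{-\alpha}+e_{-\alpha}e_\alpha)\,d\alpha+2J(dx)\]
The Yangian quantises the group of series $L(u)=\exp(L_1u^{-1}+L_2u^{-2}+\cdots)$,
with the Poisson bracket
\[\{L(v)\stackrel{\otimes}{,}L(u)\}=\left[\frac{\Omega}{v-u},L(v)\otimes L(u)\right]\]
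where $\Omega$ is the Casimir tensor. Up to scale, $y$ and $J(y)$ quantise $(L_1,y)$
and $(L_2,y)$. Let $L^\alpha$ be the coefficient of $e_\alpha$ in $L_1$. The classical
limit of the connection is the system $d_xL=\{\sfH,L\}$, where
\[\sfH=(L_2,dx)+\frac12\sum_{\alpha>0}\frac{e^\alpha+1}{e^\alpha-1}\,
L^\alpha L^{-\alpha}\,d\alpha\]

\begin{prop}
Let $Y_\pm$ solve $\RH(x,\varphi;\bS)$ for $x$ in an open set, and put
\[\sfA(u)=Y_+(u+\half)Y_+(u-\half)^{-1}\aand L(u)=e^{-x/2}\sfA(u)e^{-x/2}\]
Then $L$ is rational, is regular away from the points $m_f$, and $L(\infty)=1$.
Moreover,
\[d_xL=\{\sfH,L\}\aand-(\Phi_1,dx)=\sfH\]
\end{prop}
\begin{pf}
Since $S$ is periodic, $Y_+$ may be replaced by $Y_-$ in the definition of $\sfA$.
Comparing singularities, and using Lemma \ref{ss:local}(2), gives the first claim.

Denote conjugation by $e^{-x/2}$ and $e^{x/2}$ by a prime and a double prime. Then
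$L=\Phi'(u+\half)\exp(\theta/u+O(u^{-3}))\,\Phi''(u-\half)^{-1}$. Hence
$L_1=\Phi_1'+\theta-\Phi_1''$, so that the coefficient of $e_\alpha$ in $\Phi_1$ is
$-L^\alpha/(2\sinh(\alpha/2))$. At the next order,
\[(L_2,dx)=-(\Phi_1,dx)-\half([\Phi_1',\Phi_1''],dx)
=-(\Phi_1,dx)-\half\sum_{\alpha>0}\coth(\alpha/2)L^\alpha L^{-\alpha}d\alpha\]
which is the last identity.

The form $d_xY_\pm Y_\pm^{-1}$ is entire in $u$, and therefore equal to
$u\,dx+[\Phi_1,dx]$. It follows that
\begin{align*}
d_xL&=u[dx,L]+[\Phi_1',dx]L-L[\Phi_1'',dx]\\
&=[u\,dx+\Xi,L]+\half\left([L_1,dx]L+L[L_1,dx]\right)
\end{align*}
where $\Xi=\half\sum_{\alpha\in\Delta}\coth(\alpha/2)L^\alpha e_\alpha\,d\alpha$. On the
other hand, expanding the Poisson bracket in $v^{-1}$ gives
\[\{(L_1,y),L\}=[y,L],\qquad
\{(L_2,y),L\}=u[y,L]+\half\left([L_1,y]L+L[L_1,y]\right)\]
so that $\{\sfH,L\}$ is the same expression.
\end{pf}

\section{Monodromy}\label{se:monodromy}

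\subsection{Wall crossing}\label{ss:wall}

Let $\bar n_j\in G$ be the value of $n_j$ at $z=1$.

\begin{lem}
Let $\varphi<\varphi'$ and $x\in U_\varphi$.
\begin{enumerate}
\item If $x\in U_{\varphi'}$, then $\RH(x,\varphi;\bS)$ and $\RH(x,\varphi';\bS)$
have the same solutions, with the same $\Phi_1$.
\item If $s_jx\in U_{\varphi'}$, then $Y_\pm$ solves $\RH(x,\varphi;\bS)$ if and
only if
\[\widetilde Y_+=\bar n_jY_+\exp(-\xi_+e_j)n_j^{-1},\qquad
\widetilde Y_-=\bar n_jY_-\exp(\xi_-f_j)n_j^{-1}\]
solves $\RH(s_jx,\varphi';T_j\bS)$. In that case,
$\widetilde\Phi_1=\Ad(\bar n_j)\Phi_1$.
\end{enumerate}
\end{lem}
\begin{pf}
(2) Condition (R1) for $\widetilde Y$ is equivalent to (R1) for $Y$, by \eqref{eq:T}.
Set $Y'_\pm=\bar n_j^{-1}\widetilde Y_\pm n_j$. Since $n_0=z^{-\vartheta}\bar n_0$, we
have, for every $j$,
\[\bar n_j\,e^{ux}(\pm u)^\theta\,n_j^{-1}=e^{u\,s_jx}(\pm u)^{\bar s_j\theta}\]
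Thus (R2) for $\widetilde Y$ says that $\Phi'_\pm=Y'_\pm(\pm u)^{-\theta}e^{-ux}$ tends
to $1$ in the half--planes $\Pi'_\pm$ attached to $\varphi'$.

The plane is the union of the four sectors $\pm\mathsf R$ and $\pm\mathsf N$, where
$\mathsf R=\Pi_+\cap\Pi'_+$ and $\mathsf N=\Pi_-\cap\Pi'_+$. The sector $\mathsf N$ lies
in the upper half--plane. By \eqref{eq:k},
\begin{align*}
Y'_+&=Y_+\exp(-\xi_+e_j)&&\text{on }\mathsf R&
Y'_+&=Y_-\,e^{\pi\iota\theta}k_+&&\text{on }\mathsf N\\
Y'_-&=Y_-\exp(\xi_-f_j)&&\text{on }-\mathsf R&
Y_+&=Y'_-\,k_-e^{-\pi\iota\theta}&&\text{on }-\mathsf N
\end{align*}
Now $s_j$ permutes the positive affine roots other than $\alpha_j$. Checking on the
boundary rays, we find that $\Re(u\alpha_j(x))<0$ on $\mathsf R$, and that
$\Re(u\gamma(x))<0$ on $\mathsf N$ for every positive $\gamma\neq\alpha_j$. By (E), on
each of the four sectors the relevant $\Phi$ and $\Phi'$ differ by a factor which tends
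to $1$ exponentially. This proves (2).

(1) is proved in the same way with $Y'=Y$, since now $\Re(u\gamma(x))<0$ on $\mathsf N$
for all positive $\gamma$.
\end{pf}

\subsection{}\label{ss:global}

\begin{thm}
Let $\tau$ be a $\tau$--function for $(0,\bS)$. Then $\tau$ extends holomorphically to
$\wth\times\cP$. For any $\sfb\in B$ and any $\varphi$, the function
$x\mapsto\tau(\sfb^{-1}x)$ on $U_\varphi$ is a $\tau$--function for
$(\varphi,\sfb\cdot\bS)$.
\end{thm}
\begin{pf}
Call an angle $\varphi$ regular for $x\in\wth$ if $x\in\sfb^{-1}U_\varphi$ for some
$\sfb$, which is then unique. Let $\mathsf f$ be a holomorphic function on the product of
a neighbourhood of $x$ with $\cP$. Say that $\mathsf f$ is \emph{admissible} at
$(x,\varphi)$ if $\mathsf f\circ\sfb^{-1}$ is a $\tau$--function for
$(\varphi,\sfb\cdot\bS)$ near $\sfb x$. By Proposition \ref{ss:tau}, $\mathsf f$ then
extends to $\sfb^{-1}U_\varphi\times\cP$ and is admissible throughout.

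We claim that admissibility at $x$ does not depend on the regular angle. Let
$\varphi<\varphi'$ be two such angles. By the previous paragraph, we may move $x$
slightly. We may therefore assume that, as the angle increases from $\varphi$ to
$\varphi'$, the point \eqref{eq:line} crosses finitely many walls, one at a time.

As long as it stays in one alcove, admissibility is unchanged, by Lemma
\ref{ss:wall}(1). Let $\psi<\psi'$ be angles on either side of one wall, with
$\sfb x\in U_\psi$. Then $\sfb_j\sfb x\in U_{\psi'}$ for some $j$, by \ref{ss:B}. Lemma
\ref{ss:wall}(2) identifies the solutions of $\RH(\sfb x,\psi;\sfb\cdot\bS)$ with those of
$\RH(\sfb_j\sfb x,\psi';\sfb_j\sfb\cdot\bS)$, and does so at all nearby points. It
preserves the form $(\Phi_1,dx)$, since $\Ad(\bar n_j)$ acts on $\h$ as $\bar s_j$. This
proves the claim.

Any path in $\wth$ is covered by a finite chain of sets $\sfb^{-1}U_\varphi$. By the
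claim, $\tau$ extends from each of these sets to the next, and remains admissible. Since
$\wth$ is simply connected, the theorem follows.
\end{pf}

\begin{rem}
In Lemma \ref{ss:wall}(2), the matrix $\sfA(u)$ is replaced by
$\bar n_j\sfA(u)\bar n_j^{-1}$. The operators $T_j$ therefore give the monodromy of the
solutions of the classical Casimir connection described in \ref{ss:casimir}, as well as
that of their $\tau$--functions.
\end{rem}

\section{The Coulomb gas}\label{se:gas}

In this section and the next, $(a,m)$ is generic and $x\in\cC$.

\subsection{}

Define $H$--valued meromorphic functions by
\begin{align*}
\Gamma_+(u)&=\prod_f\Gamma(\half+u-m_f)^{\varpi_f}\prod_k\Gamma(\half+u-a_k)^{-\alpha_k}\\
\Gamma_-(u)&=\prod_f\Gamma(\half-u+m_f)^{-\varpi_f}\prod_k\Gamma(\half-u+a_k)^{\alpha_k}
\end{align*}
and set $\theta=\sum_ka_k\alpha_k-\sum_fm_f\varpi_f$. By Stirling's formula and
\eqref{eq:conformal},
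\begin{equation}\label{eq:stirling}
\Gamma_\pm(u)=(\pm u)^\theta\exp\Big(\frac1{2u}\Big(\sum_fm_f^2\varpi_f
-\sum_ka_k^2\alpha_k\Big)+O(u^{-2})\Big)
\end{equation}
for $\pm\Re u\geq0$. The ratio
\[S_H=\Gamma_-^{-1}\Gamma_+=\prod_f\cos\pi(u-m_f)^{-\varpi_f}
\prod_k\cos\pi(u-a_k)^{\alpha_k}\]
is a rational function of $z$, equal to $e^{\pi\iota\theta}$ at $0$ and to
$e^{-\pi\iota\theta}$ at $\infty$.

Let $X$ be the union of the disjoint sets $X_k=a_k+\half+\Z$. Define nonzero numbers
$r_k,\bar r_k$ by
\begin{gather}
r_k=\eta_k\,e^{\pi\iota\nu_k(a_k+1/2)}
\prod_{l\neq k}\left(\frac{\sin\pi(a_l-a_k)}\pi\right)^{d_{lk}}\label{eq:r}\\
r_k\bar r_k=\lim_{u\to v}\,(u-v)^2S_H(u)^{-\alpha_k}\qquad(v\in X_k)\label{eq:rbar}
\end{gather}
We call $v\in X_k$ positive or negative according to the sign of $v-a_k$, and attach to
it a root, a root vector and a number by
\[(\beta_v,E_v,c_v)=\begin{cases}
\left(\alpha_i,\ e_i,\ r_k\,(e^{vx}\Gamma_+(v))^{\alpha_i}\right)&\text{if $v$ is positive}\\
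\left(-\alpha_i,\ f_i,\ \bar r_k\,(e^{vx}\Gamma_-(v))^{-\alpha_i}\right)&\text{if $v$ is negative}
\end{cases}\]
where $k\in K_i$. By \eqref{eq:stirling}, the numbers $c_v$ decay exponentially, locally
uniformly in all the parameters.

\subsection{Correlation functions \cite[Ch. 5]{Ka}}

Let $\varepsilon:Q\times Q\to\{\pm1\}$ be the bimultiplicative map with
$\varepsilon(\alpha_k,\alpha_l)=(-1)^{d_{lk}}$, and $V_Q$ the corresponding lattice vertex
algebra. By the Frenkel--Kac theorem, $V_Q$ is the level one integrable vacuum module of
the affine Lie algebra of $\g$. Its weight one subspace is $\g$, with
$e_i=\mathbf e^{\alpha_i}$ and $f_i=-\mathbf e^{-\alpha_i}$.

For a finite subset $A\subset X$, set $\gamma_A=\sum_{v\in A}\beta_v$. Let $w_A$ be the
matrix coefficient of $\prod_{v\in A}c_vE_v(v)$ between the vacuum and
$\mathbf e^{\gamma_A}$. For any ordering of $A$,
\begin{equation}\label{eq:w}
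w_A=(-1)^{\#\{v\in A\text{ negative}\}}\prod_{v\in A}c_v
\prod_{v<v'}\varepsilon(\beta_v,\beta_{v'})\,(v-v')^{(\beta_v,\beta_{v'})}
\end{equation}

Say that $v\in X$ is \emph{occupied} if it is positive and in $A$, or negative and not in
$A$. The occupied points of $X_k$ are $a_k+p_k+(\lambda_k)_s-s+\half$, $s\geq1$, for a
unique integer $p_k$ and partition $\lambda_k$. This is a bijection between the sets $A$
and the pairs $(p,\lambda)$, under which $\gamma_A=\sum p_k\alpha_k$.

\subsection{}\label{ss:match}

\begin{prop}
Let $Z_\lambda(a)$ be the term of $Z$ indexed by $\lambda$. Then
\[\cZ_0(x;a)\,w_A=\eta^p\,\cZ_0(x;a+p)\,Z_\lambda(a+p)\]
\end{prop}
\begin{pf}
Set $\Gamma_A(u)=\Gamma_+(u)\prod_{v\in A}(u-v)^{\beta_v}$. Suppose that $A'$ is obtained
from $A$ by occupying an empty point $v\in X_k$. Then
$\Gamma_{A'}=(u-v)^{\alpha_k}\Gamma_A$, and
\begin{equation}\label{eq:step}
w_{A'}/w_A=\varepsilon(\alpha_k,\gamma_A)\,r_k\,(e^{vx}\Gamma_A(v))^{\alpha_k}
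\end{equation}
If $v$ is positive, this is clear from \eqref{eq:w}. If $v$ is negative, then
$A=A'\sqcup\{v\}$, and it follows from $\varepsilon(\alpha_k,\alpha_k)=-1$ and from
\[c_v^{-1}=r_k\lim_{u\to v}(u-v)^{-2}(e^{ux}\Gamma_+(u))^{\alpha_k}\]
which is \eqref{eq:rbar}.

Write $\hat a=a+p$. Assume first that all $\lambda_k$ are empty. Then $\Gamma_A$ is
$\Gamma_+$ with $a$ replaced by $\hat a$, and increasing $p_k$ by one occupies
$v=\hat a_k+\half$. This multiplies $\eta^p\cZ_0(x;\hat a)$ by
\[\eta_k\,e^{v(\alpha_k(x)+\pi\iota\nu_k)}\prod_{f\in F_i}\Gamma(1+\hat a_k-m_f)
\prod_{l\neq k}\Gamma(1+\hat a_k-\hat a_l)^{d_{kl}}\,\Gamma(\hat a_l-\hat a_k)^{-d_{lk}}\]
where $k\in K_i$. By the reflection formula, this is $(e^{vx}\Gamma_A(v))^{\alpha_k}$ times
the right--hand side of \eqref{eq:r} evaluated at $\hat a$. The latter equals
$(-1)^{\sum_ld_{lk}p_l}r_k=\varepsilon(\alpha_k,\gamma_A)r_k$, in agreement with
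\eqref{eq:step}. Since $w_\emptyset=1$, the identity holds for empty partitions and all $p$.

Now add a box of content $c$ to $\lambda_k$, and put $u_0=\hat a_k+c$. This moves an occupied
point from $u_0-\half$ to $u_0+\half$. By induction on the number of boxes,
\[\Gamma_A(u+\half)\,\Gamma_A(u-\half)^{-1}=\prod_f(u-m_f)^{\varpi_f}
\prod_l\sfy_{\lambda_l}(u-\hat a_l)^{-\alpha_l}\]
Apply \eqref{eq:step} twice to the configuration in which both points are empty. We find
that $w_A$ is multiplied by
\begin{equation}\label{eq:box}
e^{\alpha_k(x)}\prod_{f\in F_i}(u_0-m_f)\cdot\sfy'_{\lambda_k}(c)^{-2}
\prod_{l\neq k}\sfy_{\lambda_l}(u_0-\hat a_l)^{-(\alpha_k,\alpha_l)}
\end{equation}
On the other hand, \eqref{eq:Ny} shows that $N_{\lambda_k\lambda_l}(\hat a_k-\hat a_l)$ and
$N_{\lambda_l\lambda_k}(\hat a_l-\hat a_k)$ are multiplied by
$\sfy_{\lambda_l}(u_0-\hat a_l)$ and $-\sfy_{\lambda_l}(u_0-\hat a_l)$ respectively, for
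$l\neq k$. It also shows that $N_{\lambda_k\lambda_k}(0)$ is multiplied by
\[-\lim_{u\to0}\sfy_{\lambda_k}(c+u)\,\sfy_{\lambda_k}(c-u)\,\frac{u^2-1}{u^2}
=-\sfy'_{\lambda_k}(c)^2\]
The signs combine to $(-1)^{\nu_k}$, so $Z_\lambda(\hat a)$ is also multiplied by
\eqref{eq:box}.
\end{pf}

\subsection{Convergence}\label{ss:conv}

We use Onsager's electrostatic inequality \cite{On} in the following form. If roots
$\beta_1,\ldots,\beta_n$ with sum zero are placed at points $v_1,\ldots,v_n$ whose mutual
distances are at least $2\delta$, then
\begin{equation}\label{eq:onsager}
\prod_{r<s}|v_r-v_s|^{(\beta_r,\beta_s)}\leq\delta^{-n}
\end{equation}
Indeed, spread each $\beta_r$ uniformly over the circle of radius $\delta$ around $v_r$. The
logarithmic energy of the resulting measure is
$-2\sum_{r<s}(\beta_r,\beta_s)\log|v_r-v_s|-2n\log\delta$. It is nonnegative, because the
total mass is zero and the form on $Q$ is positive definite.

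Fix $\delta>0$ such that the points of $X$ are more than $4\delta$ apart.

\begin{prop}
The series $\tau_0=\sum_{\gamma_A=0}w_A$ converges absolutely and locally uniformly in
$(x,a,m,\eta)$, and $\tau=\cZ_0\,\tau_0$. For fixed $(a,m,\eta)$, it does not vanish
identically in $x$.
\end{prop}
\begin{pf}
By \eqref{eq:onsager}, the series is dominated by $\prod_v(1+|c_v|/\delta)$. The identity
follows from Proposition \ref{ss:match}.

Replacing $x$ by $x-s\rho$ multiplies $w_A$ by $e^{-s\,l(A)}$, where
$l(A)=\sum_{v\in A}(\beta_v,\rho)v$. Order $\C$ lexicographically, by real and then imaginary
part. There is exactly one $A^*$ with $\gamma_{A^*}=0$ whose occupied points form an initial
segment of $\bigcup_{k\in K_i}X_k$ for each $i$. Any other $A$ with $\gamma_A=0$ is obtained
from it by moving points upwards, so that $l(A)>l(A^*)$. By dominated convergence, the mean
of $e^{s\,l(A^*)}\tau_0(x-s\rho)$ over $0\leq s\leq T$ tends to $w_{A^*}\neq0$ as
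$T\to\infty$.
\end{pf}

\section{Solution of the Riemann--Hilbert problem}\label{se:solution}

\subsection{The connection matrix}\label{ss:S}

Let $z_k=-e^{2\pi\iota a_k}$ be the image of $X_k$. There are unique rational functions
$S_\pm(z)$ with values in $N_\pm$, regular away from the points $z_k$, such that
$S_+(\infty)=1$, $S_-(0)=1$ and, near $v\in X_k$ with $k\in K_i$,
\begin{equation}\label{eq:Spm}
S_+\in\exp\Big(\frac{r_ke_i}{u-v}\Big)N_+(\cO)\aand
S_-^{-1}\in\exp\Big(\frac{\bar r_kf_i}{u-v}\Big)N_-(\cO)
\end{equation}
They are constructed by induction on the height of roots. At each step, one needs a rational
function with given principal parts and a given zero. In particular, $S_+$ depends
algebraically on $(z_k,r_k)$, and $S_-$ on $(z_k,\bar r_k)$. Set
\[S=S_-S_HS_+\aand\bS(a,\eta)=(\theta,S)\]

\begin{lem}
$\bS(a,\eta)$ lies in $\cM$, and depends holomorphically on $(a,m,\eta)$.
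\end{lem}
\begin{pf}
The only point which is not clear is that $S$ is regular at $z_k$. Put $s=u-v$, and write
$S_H=s^{\alpha_i}h$ with $h\in H(\cO)$. By \eqref{eq:Spm}, up to regular factors on both
sides, $S$ is the image of
\[\begin{pmatrix}1&0\\-\bar r_k/s&1\end{pmatrix}
\begin{pmatrix}s&0\\0&1/s\end{pmatrix}
\begin{pmatrix}1&r_kh^{\alpha_i}/s\\0&1\end{pmatrix}
=\begin{pmatrix}s&r_kh^{\alpha_i}\\-\bar r_k&(1-r_k\bar r_kh^{\alpha_i})/s\end{pmatrix}\]
under the homomorphism $SL_2\to G$ attached to $\alpha_i$. This is regular by \eqref{eq:rbar}.
\end{pf}

\subsection{The current}\label{ss:current}

Let $X^\delta$ be the union of the discs $|u-v|<2\delta$, $v\in X$, and set
$g_v=\exp(c_vE_v/(u-v))$.

\begin{prop}
If $\tau_0(x)\neq0$, there is a holomorphic map $\Psi:\C\setminus X\to G$ such that
\begin{enumerate}
\item $\Psi g_v\in G(\cO)$ at each $v\in X$.
\item $\Psi=1+\Psi_1u^{-1}+O(u^{-2})$ outside $X^\delta$, and $-(\Psi_1,dx)=d_x\log\tau_0$.
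\end{enumerate}
\end{prop}
\begin{pf}
For $y\in\g$, let $y(u)=\sum y_nu^{-n-1}$ be the corresponding field of $V_Q$. Define a
$\g$--valued function $\cJ$ by the vacuum expectation values
\begin{equation}\label{eq:J}
(\cJ(u),y)=\frac1{\tau_0}\sum_A\Big\langle y(u)\prod_{v\in A}c_vE_v(v)\Big\rangle
\end{equation}
If $y\in\h$, the term indexed by $A$ vanishes unless $\gamma_A=0$, and is then
$w_A\sum_{v\in A}(\beta_v,y)/(u-v)$. If $y=\mathbf e^\beta$, it vanishes unless
$\gamma_A=-\beta$, and is then $\pm w_A\prod_{v\in A}(u-v)^{(\beta,\beta_v)}$.

Each term is thus a rational function which is $O(u^{-2})$, with poles of order at most two at
the points of $A$. By \eqref{eq:onsager}, it is bounded outside $X^\delta$ by a constant times
$|A|\prod_{v\in A}|c_v|/\delta$. By Cauchy's estimate, so are the coefficients of its principal
parts. Summing over $A$, we get
\[\cJ(u)=\sum_{v\in X}\left(\frac{P_v}{u-v}+\frac{P'_v}{(u-v)^2}\right)
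\qquad\text{with}\qquad P_v,P'_v=O(c_v),\quad\sum_vP_v=0\]
Since $c_v$ decays exponentially, $\cJ=\cJ_2u^{-2}+O(u^{-3})$ outside $X^\delta$. Since $c_v$
depends on $x$ through the factor $e^{v\beta_v(x)}$,
\begin{equation}\label{eq:J2}
(\cJ_2,dx)=\frac1{\tau_0}\sum_{\gamma_A=0}w_A\sum_{v\in A}v\,d\beta_v=d_x\log\tau_0
\end{equation}

We claim that $g_v^{-1}\cJ g_v+g_v^{-1}\partial_ug_v$ is regular at $v$. Write $E=c_vE_v$ and
$s=u-v$. In \eqref{eq:J} and in $\tau_0$, group the terms indexed by $A$ and $A\sqcup\{v\}$.
This amounts to inserting at $v$ the vector
\[|0\rangle+E_{-1}|0\rangle=\exp(E_{-1})|0\rangle\]
where we used that $E_{-1}^2|0\rangle=0$ at level one. The relations of the affine Lie algebra
give
\[y(s)\exp(E_{-1})|0\rangle=\exp(E_{-1})
\Big((\Ad(g_v^{-1})y)(s)+\frac{(E,y)}{s^2}\Big)|0\rangle\]
For any $y'\in\g$, the series $y'(s)|0\rangle$ has no negative powers of $s$. By associativity
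of the operator product, and summing over $A$, we get
$\cJ=\Ad(g_v)\cJ^{\mathrm{reg}}+E/s^2$ with $\cJ^{\mathrm{reg}}$ regular at $v$. This is the
claim.

Let $\Psi$ be a $G$--valued solution of $\partial_u\Psi=\Psi\cJ$. By the claim, it satisfies
(1), and is therefore single--valued. Two points outside $X^\delta$ of modulus at least $R$ can
be joined outside $X^\delta$ by a path along which $\int|\cJ||du|=O(1/R)$. Hence $\Psi$ has a
limit at $\infty$ outside $X^\delta$, which we normalise to be $1$. Then (2) holds with
$\Psi_1=-\cJ_2$, by \eqref{eq:J2}.
\end{pf}

\subsection{}\label{ss:kyiv}

Let $\cP$ be the manifold of all $(a,m,\eta)$ with $(a,m)$ generic.

\begin{thm}
On $(\cC\cap U_0)\times\cP$, the dual partition function \eqref{eq:tau} is a $\tau$--function
for $(0,\bS(a,\eta))$.
\end{thm}
\begin{pf}
By Proposition \ref{ss:conv}, $\tau$ is holomorphic, and does not vanish identically in $x$.
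Where $\tau\neq0$, set
\[Y_+=\Psi\,e^{ux}\,\Gamma_+S_+\aand Y_-=\Psi\,e^{ux}\,\Gamma_-S_-^{-1}\]
Then $Y_+=Y_-S$. At a positive $v\in X$, \eqref{eq:Spm} gives
$e^{ux}\Gamma_+S_+\in g_vG(\cO)$, so $Y_+$ is regular. Likewise, $Y_-$ is regular at the negative
points of $X$. Since $S$ is regular on $X$, so are both $Y_\pm$. The remaining singularities of
$Y_\pm$ are those of $\Gamma_\pm$, and lie in $\Sigma_\pm$.

For a positive root $\alpha$, we have $\Re\alpha(x)<0$ and $0<\Im\alpha(x)<2\pi$. The
$\g_\alpha$--component of $\log S_+$ is bounded outside $X^\delta$, and is $O(z^{-1})$ as
$z\to\infty$. Now $e^{u\alpha(x)}$ decays exponentially in the first quadrant, and
$z^{-1}e^{u\alpha(x)}$ in the fourth. The conjugate of $S_+$ by $e^{ux}u^\theta$ therefore tends
to $1$ exponentially on $\Pi_+\setminus X^\delta$. By Proposition \ref{ss:current} and
\eqref{eq:stirling}, $\Phi_+$ tends to $1$ there, and then on $\Pi_+$ by the maximum principle.
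The same argument, with $S_-(0)=1$, applies to $\Phi_-$.

Thus $Y_\pm$ solves $\RH(x,0;\bS(a,\eta))$, and
\[\Phi_1=\Psi_1+\half\sum_fm_f^2\varpi_f-\half\sum_ka_k^2\alpha_k\]
It follows that $-(\Phi_1,dx)=d_x\log\tau_0+d_x\log\cZ_0=d_x\log\tau$.
\end{pf}

\section{Duality theorems}\label{se:main}

\subsection{Proof of Theorem \ref{ss:thm1}}\label{ss:pf1}

By Theorems \ref{ss:kyiv} and \ref{ss:global}, $\tau$ extends holomorphically to
$\wth\times\cP$. Its mean over the torus $|\eta_k|=1$ is $\cZ_0Z$. The factor $\cZ_0$ is entire
and nonvanishing in $x$. Together with Proposition \ref{ss:conv}, this proves the theorem for
generic $(a,m)$.

It remains to remove the hyperplanes on which two parameters differ by an integer, other than
those involving two Coulomb parameters at the same node. Let $s=0$ be a local equation of such a
hyperplane, near a point which lies on no other. For $n\geq0$, the integral $\oint s^nZ\,ds$ is
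holomorphic on $\wth$. It vanishes on $\cC$, because each coefficient of the power series $Z$ is
regular at $s=0$. It therefore vanishes identically, so $Z$ extends across $s=0$. The
intersections of the hyperplanes have codimension two, and are removable by Hartogs' theorem.
The same argument, with the polydisc $|q_i|<1$ in place of $\wth$, gives convergence. \qed

\subsection{}\label{ss:dense}

We now fix the masses. The following is part (2) of Theorem \ref{ss:thm2}.

\begin{prop}
Let $\sfb\in B$. For $(a,\eta)$ outside a proper analytic subset, $\sfb\cdot\bS(a,\eta)$ is of
the form $\bS(a',\eta')$.
\end{prop}
\begin{pf}
Let $\cG$ be the product, over $f\in F$, of the orbits
$G(\cO)\backslash G(\cO)(z-\zeta_f)^{-\varpi_f}G(\cO)$ in the affine Grassmannian. It is a smooth
irreducible variety, of dimension $\sum_f(2\rho,\varpi_f)=2|K|$ by \eqref{eq:conformal}. Let
$\pi:\cM\to\cG$ map $(\theta,S)$ to the cosets of $S$.

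Suppose that $\pi(\theta_1,S_1)=\pi(\theta_2,S_2)$. Then $S_1S_2^{-1}$ is regular on $\IP^1$, and
so constant. By (M2), it lies in $H$, and equals both $e^{\pi\iota\mu}$ and $e^{-\pi\iota\mu}$,
where $\mu=\theta_1-\theta_2$. Thus
\begin{equation}\label{eq:fibre}
(\theta_1,S_1)=(\theta_2+\mu,\ e^{\pi\iota\mu}S_2)\qquad\text{with }\mu\in P
\end{equation}

The point $\pi(\bS(a,\eta))$ is given by the cosets of $(z-\zeta_f)^{-\varpi_f}S_+$, and is
algebraic in the $2|K|$ variables $(z_k,r_k)$. By \eqref{eq:fibre} and uniqueness of the Gauss
decomposition, it determines $S_+$, and therefore the pairs $(z_k,r_k)$ up to order. These points
consequently fill a subset of $\cG$ which contains a nonempty Zariski open set $\cG^\circ$.

The map $(a,\eta)\mapsto\pi(\sfb\cdot\bS(a,\eta))$ is holomorphic and has countable fibres. Its
domain is connected of dimension $2|K|$, so the preimage of $\cG\setminus\cG^\circ$ is a proper
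analytic subset. Outside of it, \eqref{eq:fibre} holds with
$(\theta_1,S_1)=\sfb\cdot\bS(a,\eta)$ and $(\theta_2,S_2)=\bS(a',\eta')$ for some $(a',\eta')$.

We claim that $\mu\in Q$. By Theorems \ref{ss:kyiv} and \ref{ss:global}, there is an $x\in U_0$ at
which the two Riemann--Hilbert problems have solutions $Y^{(1)},Y^{(2)}$. The function
\[Y_+^{(1)}(Y_+^{(2)})^{-1}=Y_-^{(1)}e^{\pi\iota\mu}(Y_-^{(2)})^{-1}\]
is a holomorphic map $\C\to G$, equal to $\Phi_\pm^{(1)}u^\mu(\Phi_\pm^{(2)})^{-1}$ on $\Pi_\pm$.
Replacing each $\Phi_\pm$ by a high order truncation of its asymptotic expansion shows that, on a
large circle, this map is homotopic to $u^\mu$. Hence $u^\mu$ is contractible, as claimed.

Write $\mu=\sum p_k\alpha_k$ with $p\in\Z^K$. Replace $a'$ by $a'+p$, and adjust $\eta'$ so that
the $r_k$ are unchanged. Then $\theta_2$ is shifted by $\mu$, $S_+$ is unchanged, $S_H$ is
multiplied by $e^{\pi\iota\mu}$ and, by \eqref{eq:rbar}, $S_-$ is conjugated by $e^{\pi\iota\mu}$.
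The new parameters therefore give $(\theta_1,S_1)$.
\end{pf}

\subsection{Proof of Theorem \ref{ss:thm2}}

Part (1) follows from \ref{ss:conv} and \ref{ss:pf1}, and part (2) is Proposition \ref{ss:dense}.
Assume that $\sfb\cdot\bS(a,\eta)=\bS(a',\eta')$. By Theorems \ref{ss:kyiv} and \ref{ss:global},
both $\tau(\sfb^{-1}x;a,\eta)$ and $\tau(x;a',\eta')$ are $\tau$--functions for
$(0,\bS(a',\eta'))$ on $U_0$. They have the same logarithmic derivative \eqref{eq:dlog}, and are
therefore proportional on $\wth$. \qed

\subsection{The dual parameters}\label{ss:explicit}

The group $B$ is generated by the $\sfb_i$, $i\in I$, and by the lifts of the translations
$x\mapsto x+2\pi\iota\mu$, $\mu\in Q$, which preserve $\cC$ \cite{vdL}. It is clear from
\eqref{eq:tau} that such a translation fixes $a$, and replaces $\eta_k$ by
$\eta_ke^{-2\pi\iota a_k(\alpha_k,\mu)}$. The generator $\sfb_i$ inverts the coupling
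$e^{\alpha_i}$, and acts on the Coulomb parameters as follows.

\begin{prop}
Let $i\in I$ and $\sfb_i\cdot\bS(a,\eta)=\bS(a',\eta')$. Up to order and modulo $\Z$, the parameters
$a'$ and $a$ agree at the nodes $j\neq i$, and the points $a'_k+\half$, $k\in K_i$, are the zeros of
$D(u)\prod_{k\in K_i}\cos\pi(u-a_k)$, where
\[D(u)=S_H(u)^{-\alpha_i}-\pi^2\sum_{k,l\in K_i}
\frac{r_k\bar r_l\,e^{\pi\iota(a_l-a_k)}}{\cos\pi(u-a_k)\cos\pi(u-a_l)}\]
\end{prop}
\begin{pf}
Let $\phi_+$ be the coefficient of $e_i$ in $\log S_+$, minus its value $\xi_+$ at $z=0$. Let
$\phi_-$ be the coefficient of $f_i$ in $\log S_-$, minus its value $\xi_-$ at $z=\infty$. By
\eqref{eq:Spm},
\[\phi_+=\pi\sum_{k\in K_i}r_k\left(\cot\pi(u-a_k-\half)+\iota\right),\quad
\phi_-=-\pi\sum_{l\in K_i}\bar r_l\left(\cot\pi(u-a_l-\half)-\iota\right)\]
so that $D=S_H^{-\alpha_i}+\phi_+\phi_-$. The component of the matrix \eqref{eq:T} in the Levi
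subgroup of $\alpha_i$ is $n_i\exp(\phi_-f_i)S_H\exp(\phi_+e_i)n_i^{-1}$. A computation in $SL_2$
shows that the diagonal factor of its Gauss decomposition is $S_H\,D^{\alpha_i}$. This must be the
function $S_H$ attached to $a'$, and the result follows by comparing divisors.
\end{pf}

\subsection{Example}

Let $\g=\mathfrak{sl}_2$ and $n_1=1$, so that there are two masses, and put $s=e^{\alpha(x)}$. By
the Cauchy identity, $Z=(1-s)^{-(a-m_1)(a-m_2)}$. Thus $\tau$ is proportional to
\[s^{a^2/2-(m_1^2+m_2^2)/4}\,(1-s)^{-(a-m_1)(a-m_2)}\]
Here $\pi^2r\bar r=\sin\pi(a-m_1)\sin\pi(a-m_2)$, and
$D(u)\cos\pi(u-a)=\cos\pi(u-m_1-m_2+a)$. The dual parameter is $a'=m_1+m_2-a$. One checks directly
that the substitution $(s,a)\mapsto(s^{-1},a')$ changes the above function by a constant factor.

\end{document}
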